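# Arthur's multiplicity formula for all long root A-packets of G₂, and their cohomology

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $F$ be a number field and $G$ the split group of type $G_2$, with simple roots $\alpha$ (long) and $\beta$ (short). Let $L\cong\mathrm{GL}_2$ and $M\cong\mathrm{GL}_2$ be the standard Levi subgroups containing $\alpha$ and $\beta$. The modulus character on $L$ is $|\det|^5$. All induction is normalized.

Let $\tau$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_F)$. Put
$$I_v=\mathrm{Ind}_L^G(\tau_v|\det|^{1/2}),\qquad \epsilon=\epsilon(\tfrac12,\mathrm{Sym}^3\tau),$$
and let $J_v$ be the Langlands quotient of $I_v$. Thus $\bigotimes J_v$ is Mundy's $\mathcal L_\alpha(\tau,1/10)$ [M1]. Let $\mathcal A^2_\tau(G)$ be the sum of all irreducible square-integrable automorphic representations nearly equivalent to $\bigotimes J_v$.

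The corresponding *long root* Arthur parameter maps the parameter of $\tau$ to the first factor, and Arthur's $\mathrm{SL}_2$ to the second factor, of
$$\widehat H=(\mathrm{SL}_2^{\rm short}\times\mathrm{SL}_2^{\rm long})/\mu_2\subset\widehat G.$$

Call $v$ *discrete* if $\tau_v$ is square-integrable. Put $\pi_v^+=J_v$, and define $\pi_v^-$ as follows.

* If $v$ is not discrete, $\pi_v^-=0$.
* If $v$ is real and $\tau_v$ has weight $k$, then $\pi_v^-$ is the quaternionic discrete series with Harish-Chandra parameter $\frac{k-4}{2}(2\alpha+3\beta)+\rho$, where $\beta$ is compact. For $k=2$ it is the corresponding limit of discrete series.
* If $v$ is finite and discrete, consider the L-parameter $\varphi_v(w,x)=(\phi_{\tau_v}(w,x),x)\in\widehat H$. Its component group in $\widehat G$ is $S_3$ if $\tau_v$ is the Steinberg representation $\mathrm{St}$, and $\mathbb Z/2$ otherwise. Its Gan–Savin packet [GS] is accordingly $\{\sigma_1,\sigma_{\rm sgn},\sigma_2\}$ or $\{\sigma_1,\sigma_{\rm sgn}\}$. Let $\pi_v^-$ be the sum of the members other than $\sigma_1$.

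**Theorem A.** *For every $F$ and every cuspidal $\tau$,*
$$\mathcal A^2_\tau(G)\cong\bigoplus_{\prod_v\eta_v=\epsilon}\ \bigotimes_v\pi_v^{\eta_v},$$
*where $\eta_v=\pm$, and $\eta_v=+$ for almost all $v$. Every summand is cuspidal, except that $\bigotimes J_v$ is residual when $L(\frac12,\mathrm{Sym}^3\tau)\ne0$.*

For even $k\ge4$, let $W_k$ be the irreducible representation of highest weight $\frac{k-4}2(2\alpha+3\beta)$.

**Theorem A′.** *The same decomposition holds for every form of $G_2$ over $F$. At a compact place one takes $\pi_v^+=0$, and $\pi_v^-=W_k$ if $\tau_v$ is the discrete series of weight $k\geq4$, and $\pi_v^-=0$ otherwise.*

Now let $F=\mathbb Q$, and let $\tau_\infty$ have weight $k\ge4$. Let $H^i_\tau$ be the summand of the full automorphic cohomology $H^i(\mathfrak g_2,K_\infty;\mathcal A_{W_k}(G)\otimes W_k)$ containing all constituents nearly equivalent to $J_f$. Put $P^\pm=\bigoplus_{\prod_p\eta_p=\pm1}\bigotimes_p\pi_p^{\eta_p}$.

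**Theorem B.** *We have $H^i_\tau=0$ for $i\ne3,4,5$. With $\Lambda=L(\frac12,\mathrm{Sym}^3\tau)$, the remaining $G(\mathbb A_f)$-modules are:*

| | $H^3_\tau$ | $H^4_\tau$ | $H^5_\tau$ | multiplicities of $J_f$ |
|---|---|---|---|---|
| $\epsilon=-1$ | $P^-$ | $P^+\oplus I_f$ | $P^-$ | $0,2,0$ |
| $\epsilon=1,\ \Lambda=0$ | $P^+$ | $P^-\oplus I_f$ | $P^+$ | $1,1,1$ |
| $\Lambda\neq0$ | $P^+$ | $P^-\oplus\ker(I_f\to J_f)$ | $P^+/J_f$ | $1,0,0$ |

At level one $\epsilon=-1$, and $\infty$ is the only discrete place. So Theorem A produces the forms that Gross's conjecture is about (see [BHLS2], [KY]).

**Corollary C.** *Every eigenform in $S_k(\mathrm{SL}_2(\mathbb Z))$ lifts to a nonzero level one quaternionic cusp form on $G_2$ of weight $k/2$, with the Hecke eigenvalues of $J_f$. The lift is unique up to a scalar.*

### Previous results

* Mundy [M1, Theorem 5.3.3] computed the Eisenstein multiplicity of $J_f$ when $\Lambda=0$. His cuspidal and total multiplicities [M1, Theorem 5.4.2] assume his Conjecture 5.4.1. He later treated the residual classes [M3].
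* Gan and Gurevich [GG] formulated the expected multiplicity formula and proved partial existence results.
* Bakić, Horawa, Li-Huerta and Sweeting [BHLS1] proved the formula for *dihedral* $\tau$ over totally real fields, assuming $L(\frac12,\tau)\ne0$ and conditions at $2$ and $\infty$.
* Takanashi proved the tempered character identities for $p$-adic $G_2$, and multiplicity formulas for *generic* parameters coming from $\mathrm{PGL}_3$ and $\mathrm{SO}_4$ [T1]. He also constructed the local $p$-adic A-packets [T2]. Those papers leave the archimedean and global theory of nontempered packets to future work.

Theorem A has no hypothesis on $F$, on $\tau$, or on any L-value. It proves Mundy's Conjecture 5.4.1, with $\#S'$ read for $\#S$ and with $\pi_v^-$ of length two when $\tau_v=\mathrm{St}$. It also determines the whole near equivalence class. Theorem B removes both the conjecture and the vanishing hypothesis from Mundy's result.

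### Method and inputs

We use the trace formula of $\mathrm{PGSO}_8$ twisted by triality, as do Gan [Ga] and Takanashi. The twisted character identities we need, including the archimedean ones, are obtained by comparing two globalizations with opposite symmetric cube root numbers.

We rely on Arthur's classification for $\mathrm{SO}_8$ ([Ar], completed by [AGIKMS]) and on the stabilization of the trace formula [MW]. Both need the twisted weighted fundamental lemma in large residue characteristic, which is supplied by the recent preprint [HD]. A reader who prefers not to use [HD] should regard our theorems as conditional on that lemma. The character identities of [T1] are used only to identify $\pi_v^-$ at finite places.

## 2. Local transfer

### Groups and Satake parameters

Let $D=\mathrm{PGSO}_8$, with its group $S_3$ of pinned automorphisms. Let $\theta\in S_3$ have order three, and put $\widetilde D=D\rtimes\theta$.

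The group $\widehat D=\mathrm{Spin}_8$ contains $\mathrm{SL}_2^4/\mu_2$, with $S_3$ permuting the first three factors. Its three 8-dimensional representations restrict to $(2_i\otimes2_j)\oplus(2_k\otimes2_4)$, where $\{i,j,k\}=\{1,2,3\}$. We have $\widehat G=\widehat D^\theta$ and $\widehat H=\{(x,x,x,y)\}$. Put $s=(1,1,1,-1)$ and $H=\mathrm{SO}_4$.

The dual groups are simply connected, so semisimple centralizers and twisted centralizers are connected. All endoscopic groups are therefore split. The elliptic ones are $G,H,\mathrm{PGL}_3$ for $G$, and $G,H,\mathrm{SL}_3$ for $\widetilde D$. The group $H$ is attached to $s$ and to $s\theta$ respectively. The automorphisms of each datum are generated by inner and central ones, and act trivially.

If $v$ is not discrete, then $\tau_v=\mu\times\mu^{-1}$ with $|\mu|=|\cdot|^a$ and $0\le a\le7/64$ [BB]. Let $c=(c_v)$ be the family of Satake classes of $\bigotimes J_v$, viewed in $\widehat G$ or in $\widehat D$. If $\tau_v$ has Satake eigenvalues $x_v^{\pm1}$, then in each 8-dimensional representation $c_v$ has eigenvalues
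$$1,\ 1,\ x_v^{\pm2},\ x_v^{\pm1}q_v^{\pm1/2}.$$
Their *exponents* $\log_{q_v}|\cdot|$ are
$$0,\ 0,\ \pm2a,\ \pm(\tfrac12-a),\ \pm(\tfrac12+a).\tag{1}$$

### Normalizations

An $S_3$-stable irreducible representation $\Pi$ of $D(F_v)$ extends to $D(F_v)\rtimes S_3$, because $H^2(S_3,\mathbb C^\times)=0$. The extension is unique up to the sign character, so the action of $\theta$ is canonical. We write $\widetilde\Pi$ for the resulting twisted character, as in [T1].

Use Whittaker-normalized transfer factors. Let $t$ be spectral transfer from $H$ to $G$, and let $\tilde t_G,\tilde t_H$ be spectral transfer from $G,H$ to $\widetilde D$. These maps take stable virtual characters to virtual characters. They preserve temperedness and ellipticity, and commute with induction [MW, Chapters I, IV, XI].

The proper $\theta$-stable standard Levi subgroups of $D$ have the following norm maps $N$ to $L$, $M$ and the split torus of $G$:
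$$\begin{array}{ll}
L_D=\mathrm{GL}_2^3/\{(z_1,z_2,z_3):z_1z_2z_3=1\},&N=g_1g_2g_3,\\
M_D=(\mathrm{GL}_2\times\mathbb G_m^3)/\{(z,z^{-1},z^{-1},z^{-1})\},&N=t_1t_2t_3\det(g)\,g,\\
T_D=\mathbb G_m^4,&N=(t_1t_2t_3,t_4).
\end{array}$$
In each case $N$ is a bijection from $\theta$-conjugacy classes to conjugacy classes. The $\theta$-stable irreducible representations are the $r^{\otimes3}$ in the first case, and the $r\circ N$ in the others. For the natural action of $S_3$, their twisted character is $\Theta_r\circ N$.

The transfer factor without $\Delta_{IV}$ is $1$ for the principal datum $G$. It is also $1$ on the proper Levi subgroups of $H$, because $s$ is central in the corresponding dual Levi subgroups. After rescaling by a positive constant, equal to $1$ for almost all $v$, twisted transfer on proper Levi subgroups is therefore $\Theta\mapsto\Theta\circ N$. Ordinary transfer on these Levi subgroups is the identity.

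Put $\mathbf I_v=\mathrm{Ind}_{L_D}^D((\tau_v|\det|^{1/2})^{\otimes3})$. Since $3a<\frac12$, both $I_v$ and $\mathbf I_v$ are standard modules even when $\tau_v$ is not tempered. Let $\mathbf J_v$ be the Langlands quotient of $\mathbf I_v$. We pull representations back along $H\to\mathrm{PGL}_2\times\mathrm{PGL}_2$, which gives stable characters, and set
$$T_v=t(\tau_v\boxtimes1),\qquad\widetilde T_v=\tilde t_H(\tau_v\boxtimes1).$$

**Lemma 1.**

(a) *If $v$ is not discrete, then $J_v$ and $\mathbf J_v$ are irreducibly induced from characters of $M$ and $M_D$. Moreover $T_v=J_v$ and $\widetilde T_v=\tilde t_G(J_v)=\widetilde{\mathbf J}_v$.*

(b) *If $v$ is discrete, then $T_v-I_v$ and $\widetilde T_v-\widetilde{\mathbf I}_v$ are tempered, and $\tilde t_G(I_v)=\widetilde{\mathbf I}_v$.*

*In particular $J_v$ has coefficient $1$ in $T_v$, and $\widetilde{\mathbf J}_v$ has coefficient $1$ in $\widetilde T_v$.*

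*Proof.* (a) We have $\tau_v\boxtimes1=\mathrm{Ind}_M^H\xi$ for a character $\xi$. The representation $\mathrm{Ind}_M^G\xi$ is a quotient of a principal series $\mathrm{Ind}\,\chi$, where $\chi$ has exponent $1$ on the positive coroot of $M$. On coroots outside $M$ its exponents are among $\pm2a$, $\pm\frac12\pm a$ and $\pm\frac12\pm3a$. These lie in $(-1,1)$.

Move $\chi$ to the dominant chamber by a shortest Weyl element. Each rank one intertwining operator used has exponent in $(-1,0)$, so it is an isomorphism. Hence $\mathrm{Ind}\,\chi\cong I_v$, and $J_v$ is the unique irreducible quotient of $\mathrm{Ind}\,\xi$.

Apply this to $\xi^{-1}$ and dualize. Then $J_v^\vee\cong J_v$ is also the unique irreducible submodule of $\mathrm{Ind}\,\xi$. Since $J_v$ occurs once in $I_v$, we get $\mathrm{Ind}\,\xi=J_v$. The same proof applies to $\xi\circ N$ on $M_D$. The identities follow because transfer commutes with induction.

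(b) We have $\tau_v\boxtimes1=\mathrm{Ind}_L^H(\tau_v|\det|^{1/2})-\tau_v\boxtimes\mathrm{St}$, where over $\mathbb R$ we write $\mathrm{St}$ for the discrete series of weight $2$. Now transfer. ∎

Test functions are $K$-finite at archimedean places. Let $\mathcal K_v$ be the space of test functions $\tilde f$ on $\widetilde D(F_v)$ whose transfer $\tilde f^G$ has vanishing stable orbital integrals.

**Lemma 2.**

(a) *The map $\tilde f\mapsto\tilde f^G$ is onto the space of stable orbital integrals of $G(F_v)$. In particular $\tilde t_G$ is injective.*

(b) *A twisted virtual character that vanishes on $\mathcal K_v$ equals $\tilde t_G(B)$ for a stable virtual character $B$.*

(c) *Let $v$ be discrete. Suppose that $\tilde t_G(B)-\widetilde{\mathbf J}_v$ involves only representations whose Langlands exponent is shorter than that of $\mathbf J_v$. Then $J_v$ has coefficient $1$ in $B$.*

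(d) *If $v$ is finite and $\tau_v=\mathrm{St}$, some $\tilde f\in\mathcal K_v$ has $\widetilde T_v(\tilde f)\neq0$.*

*Proof.* We use the following facts from [MW, I.4, IV, XI]. The spaces of twisted and of stable orbital integrals have filtrations whose graded pieces are the Weyl-invariant cuspidal functions on Levi subgroups. Dually, every virtual character is an elliptic one plus a combination of properly induced ones. For finite $v$, transfer gives
$$I_{\rm cusp}(\widetilde D)\cong SI_{\rm cusp}(G)\oplus SI_{\rm cusp}(H)\oplus SI_{\rm cusp}(\mathrm{SL}_3),\tag{2}$$
together with the dual decomposition of elliptic characters.

For proper Levi subgroups, transfer is bijective by the description of $N$, and the Weyl groups agree. Also, properly induced characters of $G$ are stable. So (a) and (b) reduce to cuspidal functions and elliptic characters. For finite $v$ they follow from (2). For complex $v$ nothing remains.

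Let $v$ be real. For each infinitesimal character, cuspidal functions and elliptic characters form dual finite-dimensional spaces, and transfer respects infinitesimal characters. Then (b) is linear algebra, and (a) reduces to the injectivity of $\tilde t_G$ on stable elliptic characters.

Such a character, if nonzero, is nonzero on a dense subset of the compact torus. The norms of the regular elements $\gamma\theta$, with $\gamma$ in a compact maximal torus of $D^\theta(\mathbb R)$, contain a nonempty open subset of that torus. The transfer factor is $1$, so the transfer is nonzero.

(c) Grade virtual characters by the exponents of the standard modules that occur in them. The nonzero degrees are properly induced, so the stable subspace is graded. The map $\tilde t_G$ is injective and preserves the grading. By hypothesis $\tilde t_G(B-I_v)$ involves only shorter exponents. Hence so does $B-I_v$.

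(d) By (2), choose a cuspidal $\tilde f$ with $\tilde f^G=0$ and with $\tilde f^H$ a pseudo-coefficient of $\mathrm{St}\boxtimes\mathrm{St}$. ∎

## 3. The discrete spectrum of PGSO₈

### Arthur's results for SO₈

Consider the discrete parameter
$$\psi=1\boxplus\mathrm{Ad}\,\tau\boxplus\tau[2]$$
of split $\mathrm{SO}_8$. Arthur attaches to it a finite group $\mathcal S_\psi$, local packets $\Pi_{\psi_v}$, and characters $\langle\cdot,\pi_v\rangle$. His element $s_\psi$ is our $s$, which acts by $-1$ on $\tau[2]$. We use three facts.

**(A1)** The part of $\mathcal A^2(\mathrm{SO}_8)$ with the Satake parameters of $\psi$ is the sum of the $\pi\in\bigotimes_v\Pi_{\psi_v}$ with $\langle\cdot,\pi\rangle=\epsilon_\psi$ [Ar, Theorem 1.5.2]. Each occurs once, since $\psi$ has an odd-dimensional summand. The ambiguity up to local outer automorphisms in that theorem disappears by Lemma 3. Arthur's sign is
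$$\epsilon_\psi(s)=\epsilon(\tfrac12,\tau\times(1\boxplus\mathrm{Ad}\,\tau))=\epsilon(\tfrac12,\tau)^2\,\epsilon=\epsilon .$$

**(A2)** The packet $\Pi_{\psi_v}$ contains the L-packet of $\phi_{\psi_v}$, and $\langle s,\cdot\rangle=1$ on that L-packet [Ar, Proposition 7.4.1]. The constituents of $\mathbf J_v|_{\mathrm{SO}_8}$ lie in it. Indeed, they are Langlands quotients of $\tau_v|\det|^{1/2}\rtimes r$ with $r\subset(\tau_v\boxtimes\tau_v)|_{\mathrm{SO}_4}$.

**(A3)** The similitude character $\mathrm{sim}$ identifies the cokernel of $\mathrm{SO}_8(F_v)\to D(F_v)$ with $F_v^\times/F_v^{\times2}$. For $y\in\mathcal S_\psi$, let $\kappa_y$ be the determinant of the $(-1)$-eigenspace of $y$ in $\psi$. Conjugation by $g\in D(F_v)$ preserves $\Pi_{\psi_v}$, and
$$\langle y,\pi_v^g\rangle=\kappa_y(\mathrm{sim}\,g)\,\langle y,\pi_v\rangle .$$
This holds because conjugation by $g$ multiplies the transfer factor attached to $y$ by $\kappa_y(\mathrm{sim}\,g)$ [X2, §3]. One then applies the character identities [Ar, Theorem 2.2.1].

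**Lemma 3.** *The packet $\Pi_{\psi_v}$ is multiplicity free, and its members are stable under $\mathrm O_8(F_v)$.*

*Proof.* If $v$ is not discrete, the packet is by construction the set of constituents of $(\mu\circ\det)\times\mu^2\rtimes1$. This representation is $\mathbf J_v|_{\mathrm{SO}_8}$, by Lemma 1. The representations $r$ in (A2) are distinct. They are $\mathrm O_4$-stable, because their parameter contains the trivial character. The claim follows.

For finite discrete $v$, multiplicity one is Mœglin's theorem [Mo]. Stability holds because $\psi_v$ has an odd-dimensional orthogonal summand [X1, §8].

For real $v$ and $k\ge4$, the packet is the Adams–Johnson packet [AMR]. It consists of distinct modules $A_{\mathfrak q}(\lambda)$. Their Levi factors are inner forms of $\mathrm U(1)\times\mathrm U(2)\times\mathrm{SO}(2)$, and $\lambda$ is trivial on $\mathrm{SO}(2)$. A reflection in $\mathrm O(2)$ fixes these data.

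For $k=2$, the packet is the translate of the packet for large $k$ [MR]. The infinitesimal character moves from $(k-1,\frac k2,\frac k2-1,0)$ to $(1,1,0,0)$, in the closure of the same chamber. Such a translation sends distinct irreducibles to distinct irreducibles or to zero. It also commutes with the outer automorphism. ∎

### Passing to D

Let $V\subset\mathcal A^2(D)$ be the part with Satake family $c$. It is stable under $S_3$.

**Proposition 4.** *As an $\mathrm{SO}_8(\mathbb A)$-module, $V$ is the multiplicity-free sum of the $\pi\in\bigotimes_v\Pi_{\psi_v}$ with trivial central character and $\langle s,\pi\rangle=\epsilon$.*

*Proof.* Quadratic Hecke characters act on $\mathcal A^2(D)$ through $\mathrm{sim}$. Twisting multiplies Satake classes by powers of $z=(-1,-1,1,1)$, which acts by $-1$ in the half-spin representations.

We have $zc_v\sim c_v$ if and only if $-\{x_v^{\pm1}\}=\{x_v^{\pm1}\}$. In one direction, conjugate in the first two copies of $\mathrm{SL}_2$. In the other, compare the eigenvalues of exponent greater than $\frac14$. So the stabilizer of $c$ is the finite group $X=\{\chi:\tau\otimes\chi\cong\tau\}$.

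*Step 1. If an irreducible $\Pi\subset\mathcal A^2(D)$ restricts into the class of $\psi$, then a quadratic twist of $\Pi$ lies in $V$.*

The Satake classes of $\Pi$ are $c_v$ or $zc_v$. So the restriction of $\Pi^\theta$ has a discrete parameter $\boxplus\,\mu_i[d_i]$ whose eigenvalues are those of $c_v$ multiplied by a sign $e_v$.

By (1), no two exponents differ by $2$, so all $d_i\le2$. Unitary cuspidal representations have exponents in $(-\frac12,\frac12)$, so some $d_i=2$. Two exponents differing by $1$ must both be among the last four in (1). Also $\mu_i$ is symplectic when $d_i=2$, so it has even degree.

Hence the terms with $d_i=2$ form a single $\tau'[2]$, where $\tau'$ is cuspidal on $\mathrm{PGL}_2$ with eigenvalues $e_vx_v^{\pm1}$. The representations $\tau$ and $\tau'$ have the same adjoint lift. By [Ra, Theorem 4.1.2], $\tau'=\tau\otimes\chi$, and $\chi^2=1$ by comparing central characters. The criterion above gives $\chi\Pi\subset V$.

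*Step 2. Restriction of functions identifies $V^X$ with the part of* (A1) *having trivial central character.*

For a compact open $K\subset D(\mathbb A_f)$, let $U_K$ be generated by $D(F)$, $K$, and the image of $\mathrm{SO}_8(\mathbb A)$. It is the common kernel of a finite group $Y_K$ of quadratic Hecke characters.

A square-integrable form on $\mathrm{SO}_8$ with trivial central character extends to $U_K$ for small $K$. This is because, for small $K$, an element of $K$ with similitude in $F^\times\mathbb A^{\times2}$ comes from $\mathrm{SO}_8(\mathbb A)$ and fixes the form. Extend by zero to $D(\mathbb A)$. Now Step 1 and averaging over $X$ give surjectivity.

Suppose $\phi\in V^X$ restricts to zero. Then it vanishes on some $U_K$ with $Y_K\supset X$, so $\sum_{\chi\in Y_K/X}\chi\phi=0$. These summands have different Satake families. Thus $\phi=0$.

*Step 3.* The space $V^X$ consists of the forms in $V$ supported on the common kernel of $X$. Hence $V=\bigoplus_g gV^X$, where $g\in D(\mathbb A_f)$ runs over representatives of the dual group $\widehat X$.

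According as $|X|=1,2,4$, the representation $\mathrm{Ad}\,\tau$ has $1,2,3$ cuspidal summands. The one-dimensional summands are the nontrivial elements of $X$. Therefore $|\mathcal S_\psi|=2|X|$, and $y\mapsto\kappa_y$ is an isomorphism $\mathcal S_\psi/\langle s\rangle\to X$.

By (A1) and (A3), the spaces $gV^X$ account once for each character of $\mathcal S_\psi$ taking the value $\epsilon$ at $s$. ∎

Let $\mathcal P_v$ be the set of $\theta$-stable irreducible representations of $D(F_v)$ whose restriction contains a member $\pi_v$ of $\Pi_{\psi_v}$. For $\Pi\in\mathcal P_v$ put $e(\Pi)=\langle s,\pi_v\rangle$. This is well defined by (A3).

Each $\pi_v$ lies in at most one member of $\mathcal P_v$. Indeed, two such members have the form $\Pi$ and $\Pi\omega$, with $\omega$ a quadratic character of the similitude. The operator $1+\theta+\theta^2$ kills the centre of $\mathrm{Spin}_8$, so
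$$\omega^{\theta^2}=\omega\,\omega^\theta.\tag{3}$$
Stability under $\theta$ gives $\Pi\omega^\theta\cong\Pi\omega^{\theta^2}$. Hence $\Pi\cong\Pi\omega$.

Thus $\mathcal P_v$ is finite. By this uniqueness and Lemma 3, its members are $S_3$-stable. Define
$$\widetilde A_v=\sum_{\Pi\in\mathcal P_v}\widetilde\Pi,\qquad\widetilde B_v=\sum_{\Pi\in\mathcal P_v}e(\Pi)\,\widetilde\Pi .$$
These depend only on $\tau_v$. Both contain $\widetilde{\mathbf J}_v$ with coefficient $1$, by (A2). Both equal $\widetilde{\mathbf J}_v$ if $v$ is not discrete.

**Proposition 5.** *The twisted character of $V$ is $\frac12\prod_v\widetilde A_v+\frac\epsilon2\prod_v\widetilde B_v$.*

*Proof.* Since $V$ is multiplicity free, only its $\theta$-stable constituents contribute. By Proposition 4, each has components in $\mathcal P_v$, with $\prod e(\Pi_v)=\epsilon$.

Conversely, let $\Pi^0=\bigotimes\Pi_v^0$ satisfy these conditions. By Proposition 4, some irreducible $\Pi\subset V$ shares an $\mathrm{SO}_8(\mathbb A)$-constituent with $\Pi^0$. So $\Pi\cong\Pi^0\omega$ for a quadratic character $\omega$ of the similitude, not necessarily automorphic.

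By (3), the constituents $\Pi^\theta$ and $\Pi^{\theta^2}$ of $V$ have isomorphic restrictions to $\mathrm{SO}_8(\mathbb A)$. They are equal, by Proposition 4. Thus $\Pi$ is $\theta$-stable, and local uniqueness gives $\Pi\cong\Pi^0$.

Each such $\Pi\subset V$ is preserved by the action of $S_3$ on automorphic forms. Hence $\theta$ acts on it by the product of the canonical local operators. Summing over $\Pi$ gives the formula. ∎

## 4. The two trace formulas

We repeatedly use the Jacquet–Shalika theorem that an isobaric representation is determined by almost all of its Satake parameters.

**Lemma 6.** *The only cuspidal data on proper Levi subgroups of $G$ with Satake family $c$ are $(L,\tau|\det|^{\pm1/2})$.*

*Proof.* In the 7-dimensional representation, $c$ gives
$$\mathrm{Ad}\,\tau\boxplus\tau|\det|^{1/2}\boxplus\tau|\det|^{-1/2}.$$
This has no trivial summand, whereas data on $M$ or on the torus give one. A datum $r$ on $L$ gives $\mathrm{Ad}\,r\boxplus r\boxplus r^\vee$, and the summands of $\mathrm{Ad}\,r$ are unitary. ∎

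The stabilization [MW, X.8] expresses the discrete part of the ordinary or twisted trace formula as $\sum_{G'}\iota_{G'}S^{G'}_{\rm disc}(f^{G'})$. The sum is over elliptic endoscopic groups, the constants are positive, and the distributions are stable. For the pair $(G,H)$ the constant is $\frac12$.

By the fundamental lemma for the spherical Hecke algebra [LMW], the identity holds separately for each Satake family. It also holds separately for each infinitesimal character. Let $S$ be the $c$-part of $S^G_{\rm disc}$.

**Proposition 7.** *There are constants $\iota_G,\iota_H>0$, independent of $\tau$, such that*
$$\mathrm{tr}(f\mid\mathcal A^2_\tau(G))=S(f)+\tfrac12\prod_vT_v(f_v),\tag{4}$$
$$\tfrac12\prod_v\widetilde A_v(\tilde f_v)+\tfrac\epsilon2\prod_v\widetilde B_v(\tilde f_v)=\iota_GS(\tilde f^G)+\iota_H\prod_v\widetilde T_v(\tilde f_v).\tag{5}$$

*Proof.* Semisimple classes of $\widehat G$ inject into those of $\widehat D$, so the same $S$ occurs in both formulas. We identify the other terms.

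*Proper Levi subgroups.* Their terms are induced from unitary discrete spectra. For $G$ they do not contribute, by Lemma 6. For $D$ they would give a parameter of $\mathrm{SO}_8$ containing some $\psi_1\boxplus\psi_1^\vee$, with $\psi_1$ unitary and discrete. But $\psi$ is a multiplicity-free sum of self-dual terms. With Proposition 5, this gives both left sides.

*The group $\mathrm{PGL}_3$.* Its families have a trivial summand in the 7-dimensional representation, so they do not map to $c$.

*The group $\mathrm{SL}_3$.* Its families come from unitary representations, so their exponents have the form $(b,0,-b)$ with $b\geq0$. In the 8-dimensional representation the exponents are $0,0,\pm b,\pm b,\pm2b$. Comparison with (1) forces $a=1/6$, which is impossible.

*The group $H$.* Its proper elliptic endoscopic groups are tori. They give only zero exponents, so they do not contribute.

Consider a representation in the discrete part of the trace formula of $H$. On each $\mathrm{SL}_2$ factor it is either trivial, with exponent $a_i=\frac12$, or it has exponent $a_i\le7/64$. If its family maps to $c$, then
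$$\max(2a_1,a_1+a_2)=\tfrac12+a.$$
So it is trivial on the second factor and not on the first. It is therefore pulled back from the quotient $H/\mathrm{SL}_2=\mathrm{PGL}_2$. The eigenvalues of exponent greater than $\frac14$ identify it with $\tau\boxtimes1$.

The $\mathrm{SL}_2(\mathbb A)$-invariant automorphic forms on $H$ are exactly the automorphic forms on $\mathrm{PGL}_2$. So $\tau\boxtimes1$ occurs once in the discrete spectrum. It occurs in no proper Levi term, since $\tau$ is cuspidal.

Finally, the twisted identity and Lemma 2(a) show that only the infinitesimal character of $\psi$ contributes to $S$. We may thus omit it from the notation. ∎

## 5. Proof of Theorem A

**Lemma 8.** *Let $\tau_w$ be a square-integrable representation of $\mathrm{PGL}_2(F_w)$, and let $u\neq w$ be a finite place. There are cuspidal representations $\tau^+,\tau^-$ with components $\tau_w$ at $w$ and $\mathrm{St}$ at $u$, such that $\epsilon(\frac12,\mathrm{Sym}^3\tau^\pm)=\pm1$.*

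*Proof.* It is standard, by the Jacquet–Langlands correspondence, that finitely many square-integrable components can be prescribed. Choose $\tau'$ with the required components, and with $\mathrm{St}$ at a further finite place $u'$. Choose a quadratic Hecke character $\chi$ that is unramified and nontrivial at $u'$, and trivial at all other discrete places of $\tau'$.

The local symmetric cube root number of $\mu\times\mu^{-1}$ is $\mu^4(-1)=1$. That of $\mathrm{St}$ is $-1$, and that of $\mathrm{St}\otimes\chi_{u'}$ is $+1$. So $\tau'$ and $\tau'\otimes\chi$ have opposite signs. ∎

**Step 1: $\widetilde A_v=\widetilde T_v$ for all $v$, and $\iota_H=\frac12$.**

At nondiscrete places the equality is Lemma 1. Let $w$ be discrete, and take $u$ and $\tau^\pm$ as in Lemma 8. Choose $\tilde f_u\in\mathcal K_u$ as in Lemma 2(d), and put
$$A=\widetilde A_u(\tilde f_u),\qquad B=\widetilde B_u(\tilde f_u),\qquad C=2\iota_H\widetilde T_u(\tilde f_u)\neq0 .$$
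These three numbers are the same for $\tau^+$ and $\tau^-$. The term $S$ vanishes on our test functions, so (5) for $\tau^\pm$ reads
$$A\prod_{v\ne u}\widetilde A_v\ \pm\ B\prod_{v\ne u}\widetilde B_v=C\prod_{v\ne u}\widetilde T_v .$$

Twisted characters are linearly independent. The coefficient of $\prod\widetilde{\mathbf J}_v$ gives $A\pm B=C$ for both signs. Thus $B=0$ and $A=C$, and so $\prod_{v\neq u}\widetilde A_v=\prod_{v\neq u}\widetilde T_v$.

Each factor contains $\widetilde{\mathbf J}_v$ with coefficient $1$, so $\widetilde A_w=\widetilde T_w$. This holds for every pair $(w,\tau_w)$, including $(u,\mathrm{St})$. Now $A=C$ gives $2\iota_H=1$.

**Step 2: the stable term.**

For every cuspidal $\tau$, equation (5) has become
$$\iota_GS(\tilde f^G)=\tfrac\epsilon2\prod_v\widetilde B_v(\tilde f_v).$$
So $\widetilde B_v$ vanishes on $\mathcal K_v$. By Lemma 2, $\widetilde B_v=\tilde t_G(B_v)$ for a unique stable virtual character $B_v$, which depends only on $\tau_v$. At nondiscrete places $B_v=J_v$.

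At discrete places, $\widetilde B_v$ has the same constituents as $\widetilde A_v=\widetilde T_v$. By Lemma 1(b), those other than $\mathbf J_v$ have shorter exponent. By Lemma 2(c), $J_v$ has coefficient $1$ in $B_v$.

Lemma 2(a) and (4) now give
$$\mathrm{tr}\,\mathcal A^2_\tau(G)=\tfrac12\prod_vT_v+\frac{\epsilon}{2\iota_G}\prod_vB_v.\tag{6}$$

**Step 3: positivity.**

Apply (6) to $\tau^-$. The multiplicity of $\bigotimes J_v$ is $\frac12(1-\iota_G^{-1})$. It is a nonnegative integer and $\iota_G>0$, so $\iota_G=1$.

Next apply (6) to $\tau^\pm$, and take the multiplicity of $\pi_w\otimes\bigotimes_{v\ne w}J_v$ for an arbitrary irreducible $\pi_w$. We obtain:
$$\tfrac12(T_w\pm B_w)\ \text{ have nonnegative integer coefficients.}\tag{7}$$

**Step 4: the local packets.**

Let $v$ be discrete. We check three statements:

1. $T_v=\pi_v^++\pi_v^-$.
2. $\pi_v^+-\pi_v^-$ is stable.
3. No nonzero combination of constituents of $\pi_v^-$ is stable.

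By (7), Step 2 and statement 1, the difference $B_v-(\pi_v^+-\pi_v^-)$ involves only constituents of $\pi_v^-$. Statements 2 and 3 then give $B_v=\pi_v^+-\pi_v^-$.

*Finite $v$.* Terms in brackets occur only for $\tau_v=\mathrm{St}$. By [Mui] and [GS],
$$I_v=J_v+\sigma_1\ [+\,\sigma_2].$$
The first main theorem of [T1] says that $\sigma_1+\sigma_{\rm sgn}\,[+\,2\sigma_2]$ is stable, and that $t(\tau_v\boxtimes\mathrm{St})=\sigma_1-\sigma_{\rm sgn}$. Subtracting these from $I_v$ gives statements 2 and 1.

For $\tau_v=\mathrm{St}$, the same theorem says that $\sigma_1+\sigma_{\rm sgn}-\sigma_2$ is a transfer from $\mathrm{PGL}_3$. For the elliptic inner product, discrete series are orthonormal, and stable characters are orthogonal to transfers from proper endoscopic groups. This gives statement 3.

*Real $v$, $k\geq4$.* The Adams–Johnson packet is $\{\pi_v^+,\pi_v^-\}$, with Levi factors $\mathrm U(1,1)$ and $\mathrm U(2)$ [M1, Theorem 6.4.4]. By [AJ, Theorems 2.13 and 2.21], the character $\pi_v^+-\pi_v^-$ is stable, and $T_v$ is a multiple of $\pi_v^+\pm\pi_v^-$. The multiple is $1$ by Lemma 1. The sign is $+$ by (7).

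Stable tempered characters are combinations of L-packet sums, and each tempered L-packet has a generic member. The representation $\pi_v^-$ is not generic, because its chamber has a compact simple root. This gives statement 3.

*Real $v$, $k=2$.* Translate from $k=4$ to the wall of $\alpha$. Coherent continuation commutes with transfer and preserves stability. Since $\alpha$ is noncompact, the quaternionic discrete series goes to the nonzero limit $\pi_v^-$, which is again not generic. The Langlands quotient goes to an irreducible representation or to zero. It must go to $J_v$, since $J_v$ occurs in $T_v$. All three statements follow.

Equation (6) now reads
$$\mathrm{tr}\,\mathcal A^2_\tau(G)=\tfrac12\prod_v(\pi_v^++\pi_v^-)+\tfrac\epsilon2\prod_v(\pi_v^+-\pi_v^-).$$
This is the asserted decomposition.

By Lemma 6, the residual part has cuspidal support $(L,\tau|\det|^{1/2})$. The residual spectrum with this support is $\bigotimes J_v$ if $L(\frac12,\mathrm{Sym}^3\tau)\ne0$, and is zero otherwise [Ki]. ∎

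## 6. Proofs of Theorems A′ and B

**Proof of Theorem A′.** Any form $G'$ of $G_2$ is a pure inner form of $G$. It is split at every place except for a set of real places, where it is compact. Normalize transfer factors by the pure inner twist, so that the product formula holds. The stabilization for $G'$ gives (4), with $S=\frac\epsilon2\prod B_v$ and $\tau\boxtimes1$ both transferred to $G'$. It remains to compute these two transfers at a compact place $v$.

Properly induced characters transfer to zero. So do characters with singular infinitesimal character. Hence both transfers vanish unless $\tau_v$ has weight $k\ge4$.

In that case $I_v=J_v+D_++D_-$ for two discrete series $D_\pm$ [M3, Introduction]. By Step 4,
$$B_v=I_v-(D_++D_-+\pi_v^-),\qquad t(\tau_v\boxtimes\mathrm{St})=D_++D_--\pi_v^- .$$
The sum $D_++D_-+\pi_v^-$ is stable, so it is the sum over the discrete series L-packet.

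By [Sh], these three representations and $W_k$ correspond to the four characters of the component group $(\mathbb Z/2)^2$. Both Kottwitz signs are $+1$, so the coefficients in an endoscopic transfer are the values of these characters.

The stable sum transfers to $W_k$, so $B_v$ transfers to $-W_k$. Exactly two of the four characters are trivial on $s$, namely those of $D_\pm$. So $\tau_v\boxtimes\mathrm{St}$ transfers to $-W_k$, and $\tau_v\boxtimes1$ transfers to $+W_k$. This is the required formula, with $\pi_v^+=0$ and $\pi_v^-=W_k$. ∎

**Proof of Theorem B.** With coefficients in $W_k$, the representation $\pi_\infty^-$ has one-dimensional cohomology in degree $4$ only. The representation $\pi_\infty^+$ has one-dimensional cohomology in degrees $3$ and $5$ only [M1, §5.4]. By Theorem A,
$$\mathcal A^2_\tau(G)=(\pi_\infty^+\otimes P^\epsilon)\oplus(\pi_\infty^-\otimes P^{-\epsilon}).$$
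So the cuspidal cohomology is $P^{-\epsilon}$ in degree $4$ and $P^\epsilon$ in degrees $3$ and $5$, except that $J_f$ is removed from the latter when $\Lambda\ne0$.

By Lemma 6, exactly one Eisenstein summand $\mathcal E$ of the Franke–Schwermer decomposition contributes. Let $\mathcal I$ be the module induced from $\tau|\det|^{1/2}$ tensored with the symmetric algebra of $\mathfrak a_L$, as in [M1, §1.3]. Its cohomology is $I_f$, concentrated in degree $4$ [M1, Proposition 5.3.1].

If $\Lambda=0$, then $\mathcal E\cong\mathcal I$ [M1, Proposition 1.3.2 and Lemma 5.3.2]. This gives the first two rows.

If $\Lambda\ne0$, Grbac's theorem [M1, Theorem 1.3.5] gives an exact sequence
$$0\to\textstyle\bigotimes_vJ_v\to\mathcal E\to\mathcal I\to0.$$
Hence $\mathcal E$ has cohomology only in degrees $3,4,5$. We get $H^3(\mathcal E)=J_f$ and an exact sequence
$$0\to H^4(\mathcal E)\to I_f\to J_f\to H^5(\mathcal E)\to0 .$$
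The main theorem of [M3] says that the residual classes one degree above the middle vanish in automorphic cohomology. So $J_f\to H^5(\mathcal E)$ is zero. This gives the third row.

The last column follows because $J_f$ occurs once in each of $I_f$ and $P^+$, and does not occur in $P^-$. ∎
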